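\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\qed{{\hfill $\Box$}\medskip}
\def\pf{\noindent{\bf Proof:} }
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf Proper Holomorphic Self-Maps of
\medskip\\
Smooth Pseudoconvex Domains in $\CC^n$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl We show that a proper holomorphic self-map of a smoothly bounded pseudoconvex domain in $\CC^n$, $n\ge 2$, is an automorphism whenever it is of class $C^2$ up to the boundary. Nothing is assumed about the type of the boundary or the symmetries of the domain.
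\end{quotation}

\setcounter{section}{-1}
\section{Introduction}

Let $D\subset\CC^n$, $n\ge 2$, be a bounded pseudoconvex domain with $C^\infty$ boundary and $f:D\to D$ a proper holomorphic map. If $D$ is a ball, then $f$ is an automorphism by Alexander's theorem \cite{A}. It is a long-standing question whether this is so for every $D$ (see \cite{O1}, \cite{PSS}).

The answer is known to be positive if $D$ is strongly pseudoconvex \cite{P}, if the weakly pseudoconvex points have zero $(2n-3)$-dimensional measure \cite{DF2}, and if $\partial D$ is real-analytic \cite{BB}. Other results require symmetry. They cover complete Reinhardt domains \cite{Be}, quasi-circular domains of finite type in $\CC^2$ \cite{CPS}, and balanced domains of finite type with a plurisubharmonic defining function \cite{J}. Most of the proofs compare the branch loci of the iterates of $f$ with the zeroes of the Levi determinant, which gives little when this determinant is flat or vanishes on an open set. Opshtein introduced a dynamical approach. He settled the case of recurrent maps of domains in $\CC^2$ with a plurisubharmonic defining function and a class of complete circular domains in $\CC^2$ \cite{O1}, and studied orbits accumulating at a strongly pseudoconvex point \cite{O2}. For general domains the question has remained open even when $n=2$ and $f$ is smooth up to the boundary.

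Here we answer it in all dimensions for maps that are regular up to the boundary.

\begin{theorem}\label{main}\sl Let $D\subset\CC^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. Every proper holomorphic map $f:D\to D$ of class $C^2(\overline D)$ is an automorphism of $D$.
\end{theorem}

We do not remove the hypothesis $f\in C^2(\overline D)$. The theorem thus reduces the question to the problem of boundary regularity of proper maps. By \cite{BC}, \cite{DF3}, a proper holomorphic map between smoothly bounded pseudoconvex domains is smooth up to the boundary if the source satisfies Condition R, that is, if its Bergman projection preserves smoothness up to the boundary. This gives two corollaries with no hypothesis on the maps.

\begin{corollary}\sl If $D$ is as above and satisfies Condition R, then every proper holomorphic self-map of $D$ is an automorphism.
\end{corollary}

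Condition R holds, for instance, if $D$ has a defining function plurisubharmonic on $\partial D$ \cite{BS}, has property (P) \cite{Ca}, or has transverse symmetries \cite{Ba}. Each of these classes contains domains of infinite type.

\begin{corollary}\sl Let $D$, $D'$ be smoothly bounded pseudoconvex domains in $\CC^n$, $n\ge2$, one of which satisfies Condition R. If $f:D\to D'$ and $g:D'\to D$ are proper holomorphic maps, then both are biholomorphic.
\end{corollary}

Our starting point is the method of Isaev and Kruzhilin for Reinhardt domains \cite{IK}. They transport the torus action by the map and use the finite dimensionality of the algebra of infinitesimal CR automorphisms at a strongly pseudoconvex point. When this algebra is large, they use the fact that the map conjugates one monodromy group into another. (Tangent holomorphic vector fields are also the tool of \cite{Be}.) Our domain has no symmetry, but a map of degree greater than one creates some. Preimages under high iterates of $f$ lie very close to $\partial D$, and on that scale $D$ is almost invariant under a translation. Transporting this translation by the iterates gives local holomorphic vector fields, much as in the scaling method \cite{BP}.

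These fields are constructed in Section \ref{fields}, where we also prove that none of them is invariant under a local deck transformation at the branch locus. In Section \ref{extremal} we apply finite dimensionality to the inverse branches with nearly maximal Jacobian, and find that the critical values of all iterates lie in one closed polar set. In Section \ref{typical} we apply the monodromy argument on the complement of this set. It shows that almost all inverse branches give the same field, which then has the forbidden invariance.

\section{Preliminaries}\label{prelim}

From now on $f$ is as in Theorem \ref{main} and has degree $d\ge2$. We shall reach a contradiction. Let $J_k$ be the Jacobian of the iterate $f^k$, let $J:=J_1$, and let $V:=\{z\in D:J(z)=0\}$. By a theorem of Pinchuk, an unbranched proper holomorphic self-map of a smoothly bounded domain is an automorphism (\cite{P}, see also \cite[\S2.1]{O1}). Hence $V\ne\emptyset$.

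By \cite{DF1} there are $\eta\in(0,1)$ and a smooth defining function $\delta$, with $D=\{\delta>0\}$, such that $-\delta^\eta$ is plurisubharmonic in $D$. So is $-\log\delta$. Write $\delta\circ f=u\delta$ with $u\in C^1(\overline D)$. Near any boundary point one can achieve $\eta=2/3$ by changing the defining function \cite{DF1}, \cite{Ra}. The Hopf lemma then gives $(\delta\circ f)^{2/3}\ge c\delta$ on each inner normal, and so $u>0$ on $\overline D$. Fix $L>1$ with $L^{-1}\le u\le L$ and $\|f'\|\le L$, and put $u_k:=\prod_{j<k}u\circ f^j$.

For a real function $h$ we set $h'(x)v:=2\sum_l v_l\,\partial h/\partial z_l(x)$, so that $dh=\re h'$. Cauchy's inequality on straight discs in $D$ gives, for all holomorphic maps $F:D\to D$,
\begin{equation}\label{cauchy}
|F'(x)v|\le C\left(\frac{|\delta'(x)v|}{\delta(x)}+\frac{|v|}{\sqrt{\delta(x)}}\right),\qquad |\det F'(x)|\le C\delta(x)^{-n}.
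\end{equation}

The word {\it polar} refers to classical potential theory. Complex hypersurfaces are polar, and so are preimages of polar sets under $f$. A relatively closed polar set separates no domain and is removable for bounded holomorphic functions. A relatively closed subset of a domain is polar if and only if Brownian motion, started at some point off the set, almost surely misses it before leaving the domain.

\medskip
{\bf Chains}. Fix a smooth map $\nu:\overline D\to\CC^n$ with $\delta'\nu=1$ near $\partial D$, and put $\xi:=\delta\nu$. A {\it chain} of order $k$ is a sequence $x_0,\dots,x_k$ in $D$ with $f(x_j)=x_{j-1}$. For a chain we write
$$
Y_j:=(f^{k-j})'(x_k)\,\xi(x_k),\qquad \sigma:=\sum_{j=0}^k(j+1)\sqrt{\delta(x_j)}.
$$

\begin{lemma}\label{chain}\sl There is $C$ such that for all chains and $0\le l\le k$
\begin{equation}\label{tele}
|Y_0-(f^l)'(x_l)\xi(x_l)|\le C\sum_{j>l}\sqrt{\delta(x_j)},
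\end{equation}
\begin{equation}\label{normal}
|Y_l|\le C\sum_{j\ge l}\sqrt{\delta(x_j)},\qquad \left|\frac{\delta'(x_0)Y_0}{\delta(x_0)}-1\right|\le C\sigma .
\end{equation}
\end{lemma}

\pf The vector $b:=f'(x)\xi(x)-\xi(f(x))$ is $O(\delta(x))$. Differentiating $\delta\circ f=u\delta$, we get $\delta'(f(x))b=O(\delta(x)^2)$. By (\ref{cauchy}), $|F'(f(x))b|\le C\sqrt{\delta(x)}$ for every iterate $F$ of $f$. Summation over $x=x_{l+1},\dots,x_k$ gives (\ref{tele}). Applied to the chain $x_l,\dots,x_k$, this gives the first estimate in (\ref{normal}). The second one follows from the identity
$$
\frac{\delta'(x_0)Y_0}{\delta(x_0)}=\delta'(x_k)\nu(x_k)+\sum_{j=1}^k\frac{u'(x_j)Y_j}{u(x_j)} .
$$
\qed

Let $x_k(t)$, $t\ge0$, be the solution of $\dot x=\xi(x)$ starting at $x_k$, and let $x_j(t):=f^{k-j}(x_k(t))$. We call this {\it pushing} the chain. Note that $\dot x_j=Y_j$.

\begin{lemma}\label{push}\sl For every $c>0$ there are $\delta_c,C_c>0$ such that, if $\delta(x_j)\le\varepsilon e^{-cj}$ for all $j$ and $\varepsilon e^t\le\delta_c$, then
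$$
\frac12\le\frac{\delta(x_j(t))}{e^t\delta(x_j)}\le2,\qquad |x_j(t)-x_j|\le C_c\,(\varepsilon e^t)^{1/2}e^{-cj/2}.
$$
\end{lemma}

\pf By (\ref{normal}) for the chain $x_j,\dots,x_k$, the derivative of $\log\delta(x_j(t))$ is $1+O(\sigma(t))$. As long as all the ratios lie in $[1/4,4]$, we have $\sigma(t)\le C_c(\varepsilon e^t)^{1/2}$. For small $\delta_c$ they therefore never leave $[1/2,2]$. Integrating the bound for $|Y_j|$ gives the second estimate.\qed

{\bf Forward orbits}. We next show that forward orbits are rarely close to the zeroes of $J$.

\begin{lemma}\label{cap}\sl There are a ball $B_0\Subset D$ and $c>0$ such that $|J_k|^2\ge c\min_{\partial D}u_k^{n+1}$ on $B_0$ for all $k$.
\end{lemma}

\pf The Levi determinant $\Lambda\ge0$ of $-\delta$ is bounded and satisfies the familiar identity $|J_k|^2\,\Lambda\circ f^k=u_k^{n+1}\Lambda$ on $\partial D$ (cf. \cite{BB}, \cite{DF2}). Let $p$ be a point of $\partial D$ farthest from the origin. Then $\partial D$ is strongly convex near $p$. For small $s>0$ the cap $\Sigma:=\overline D\cap\{\re\langle z,p\rangle\ge|p|^2-s\}$ is convex, and the required inequality holds on $\Sigma\cap\partial D$.

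Cut $\Sigma$ by the complex lines parallel to a fixed non-zero vector $v$ with $\langle v,p\rangle=0$. The sections form a connected family, and their boundaries lie in $\partial D$. Those containing a zero of $J_k$ form a closed subfamily, which is also open by Hurwitz's theorem and does not contain the section $\{p\}$. Hence $J_k$ has no zeroes in $\Sigma$, and the minimum principle on the sections completes the proof.\qed

\begin{proposition}\label{forward}\sl For every compact set $K\subset D$, the upper density of $\{j:\min_K|J\circ f^j|\le r\}$ tends to $0$ as $r\to0$.
\end{proposition}

\pf We first prove that
\begin{equation}\label{mass}
k^{-1}dd^c\log|J_k|\to0\quad\hbox{as currents on $D$.}
\end{equation}
We use the following consequence of the compactness theorem and the maximum principle. If plurisubharmonic functions $\psi_k$ satisfy $\limsup\psi_k\le b$ locally uniformly, and $\liminf\psi_k\ge b$ at one point, then $\psi_k\to b$ in $L^1_{\rm loc}$.

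Suppose that $\int\log u\,dm\ge0$ for all $f$-invariant probability measures $m$ on $\partial D$. Then $\liminf k^{-1}\min_{\partial D}\log u_k\ge0$. By (\ref{cauchy}) and Lemma \ref{cap} we get $k^{-1}\log|J_k|\to0$, and (\ref{mass}) follows.

Suppose now that $\int\log u\,dm<0$ for some ergodic $m$ on $\partial D$. For any such $m$ we claim:
\begin{equation}\label{stable}
\begin{array}{l}
\hbox{for $m$-a.e. $x$ there is $z\in D$ such that}\\
\hbox{$|f^k(z)-f^k(x)|\to0$ exponentially fast.}
\end{array}
\end{equation}
Extend $f$ to a $C^2$ self-map of the sphere $\RR^{2n}\cup\{\infty\}$. The stable manifold theorem for non-invertible maps \cite{RS} gives, for $m$-a.e. $x$, a $C^1$ manifold through $x$ whose points have orbits approaching that of $x$ exponentially fast. Its tangent space at $x$ is the space $E^s$ of vectors with negative Lyapunov exponent, which is a complex subspace. The cocycle $f'$ preserves the complex tangent bundle $T^c\partial D$ and acts on the quotient by multiplication by $u$. Its Lyapunov spectrum is therefore the spectrum on $T^c\partial D$ together with $\int\log u\,dm<0$. Thus $E^s\not\subset T^c_x\partial D$, hence $E^s\not\subset T_x\partial D$, and the stable manifold meets $D$. This proves (\ref{stable}).

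In particular $\delta\circ f^k$ decays exponentially at some point of $D$. The functions $(\delta\circ f^k)^\eta$ are positive and superharmonic, so their integrals over $B_0$ decay exponentially as well. Hence $\delta(f^k(z_1))\le Ce^{-ak}$ for some $z_1\in B_0$ and $a>0$.

For $\varepsilon>0$ consider the upper semicontinuous function $\varphi:=-\log u+\varepsilon\log|J|$ on $\overline D$ and its Birkhoff sums $S_k\varphi$. The number $b:=\lim k^{-1}\max S_k\varphi$ equals $\int\varphi\,dm_1$ for some ergodic measure $m_1$ on $\overline D$. Evaluating at $z_1$ and using Lemma \ref{cap}, we get $b\ge a-C\varepsilon$. Fix $\varepsilon$ so small that $b>\varepsilon\max\log^+|J|$. Then $\int\log u\,dm_1<0$ and $\log|J|\in L^1(m_1)$. Since $\delta\circ f^k\to0$ $m_1$-almost everywhere, Poincar\'e recurrence shows that $m_1$ lives on $\partial D$.

For $m_1$-a.e. $x$ we have $k^{-1}S_k\varphi(x)\to b$ and $\log|J(f^k(x))|=o(k)$. Let $z$ be given by (\ref{stable}). As $J$ is Lipschitz, $\varphi(f^k(z))-\varphi(f^k(x))\to0$. After replacing $z$ by a point of its orbit, we obtain $k^{-1}S_k\varphi(z)\to b$. Consequently
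$$
k^{-1}\bigl(-\log\delta\circ f^k+\varepsilon\log|J_k|\bigr)=k^{-1}(S_k\varphi-\log\delta)\to b\quad\hbox{in }L^1_{\rm loc}(D).
$$
Both terms on the left are plurisubharmonic, so (\ref{mass}) holds in this case too.

Now fix $z_0\in B_0$ and a domain $D'\Subset D$ containing $K$ and $z_0$. We have $J_k=\prod_{j<k}J\circ f^j$. By (\ref{mass}) and Lelong's lower bound for the volume of a hypersurface, the $j$ for which $J\circ f^j$ has a zero in $D'$ form a set of density $0$. Put $h_j:=\log\max|J|-\log|J\circ f^j|\ge0$. For the remaining $j$, Harnack's inequality gives $h_j(z_0)\ge c\max_Kh_j$. By Lemma \ref{cap}, $\sum_{j<k}h_j(z_0)\le Ck$. The upper density in question is therefore $O(1/|\log r|)$.\qed

\section{Limit Fields}\label{fields}

Put $c_0:=(\log d)/(4n)$. A {\it branch} of order $k$ on a domain $U\subset D$ is a holomorphic map $g:U\to D$ with $f^k\circ g={\rm id}$. Its image is a component of $f^{-k}(U)$, and it assigns to each $z\in U$ the chain $x_j=f^{k-j}(g(z))$. A sequence of branches $g_i$ of orders $k_i\to\infty$ is {\it escaping} if these chains satisfy
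$$
\delta(x_j)\le Ce^{-c_0j},\qquad 0\le j\le k_i,
$$
with $C$ independent of $i$, $j$ and locally bounded in $z$. It is {\it uniformly escaping} if $C$ does not depend on $z$. Given numbers $\varepsilon_i>0$, we say that $(g_i,\varepsilon_i)$ {\it converges} if the functions $\varepsilon_i/\delta\circ g_i$ are locally uniformly bounded and, locally uniformly,
$$
g_i\to G,\qquad W_i:=\varepsilon_i\,(f^{k_i})'\circ g_i\to W\not\equiv0 .
$$
In that case $G(U)\subset\partial D$ and $\varepsilon_i\to0$. We put $Z:=W\nu(G)$. Note that
\begin{equation}\label{WY}
W_i(z)\,\nu(g_i(z))=\frac{\varepsilon_i}{\delta(g_i(z))}\,Y_0 .
\end{equation}

\begin{lemma}\label{exist}\sl Let $(g_i)$ be escaping on a simply connected domain $U$.

\noindent (i) Some subsequence converges for suitable $\varepsilon_i$.

\noindent (ii) If $(g_i,\varepsilon_i)$ converges, there is a smooth function $\kappa>0$, unique up to a constant factor, such that $X:=\kappa Z$ is holomorphic. Moreover $X\not\equiv0$, and $|d\log\kappa\,(v)|\le C|G'v|$ for all tangent vectors $v$.
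\end{lemma}

\pf (i) Let $\varepsilon_i$ be the minimum of $\delta\circ g_i$ over a fixed closed ball in $U$. Since $(\delta\circ g_i)^\eta$ is positive and superharmonic, $\varepsilon_i/\delta\circ g_i$ is locally uniformly bounded. So is $W_i$, by (\ref{cauchy}). It remains to bound $|Y_0|$ from below at the point where the minimum is attained. Fix a large $j$. By (\ref{normal}) for the chain $x_j,\dots,x_{k_i}$, we have $|Y_j|\ge c\delta(x_j)\ge cL^{-j}\delta(x_0)$. On the other hand $Y_j=(f^{k_i-j}\circ g_i)'Y_0$, so $|Y_j|\le C|Y_0|$ by Cauchy's inequality.

(ii) By (\ref{cauchy}), $W$ annihilates $\ker\delta'(G)$, so $Wv=(\delta'(G)v)Z$ for all $v$. In particular $Z\not\equiv0$. Near $z_0\in U$ put $v_0:=\nu(G(z_0))$, $m:=\delta'(G)v_0$ and $\vartheta:=\arg m$; here $m(z_0)=1$.

The function $\vartheta$ is pluriharmonic (cf. \cite{BF}). Indeed, $s^{-1}\delta(G(z)+sTv_0)\to\re(Tm(z))$ as $s\downarrow0$. Hence $-\log\re(Tm)$ is plurisubharmonic on $\{(z,T):|\arg T+\vartheta(z)|<\pi/2\}$, and this domain is pseudoconvex. The Levi condition on its two sides says that $\vartheta$ and $-\vartheta$ are plurisubharmonic.

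Choose a real $h$ with $h-i\vartheta$ holomorphic, and set
\begin{equation}\label{vk}
v:=e^{h-i\vartheta}v_0,\qquad \kappa:=\delta'(G)v=e^h|m| .
\end{equation}
Then $\kappa Z=Wv$ is holomorphic. The bound for $d\log\kappa$ at $z_0$ follows from the chain rule for $m$ and the Cauchy--Riemann equations. The ratio of two choices of $\kappa$ is real, and holomorphic where $W\ne0$, hence constant. The local choices therefore glue together on $U$.\qed

We call such an $X$ a {\it limit field}. Two properties will be used repeatedly. First, if $X$ is a limit field near $z\notin V$, then $f_*X$ is a limit field near $f(z)$: compose the branches with the local inverse of $f$. Second, suppose that the $g_i$ continue along a chain of balls and are escaping on each ball. Then the bound on $\varepsilon_i/\delta\circ g_i$ propagates by superharmonicity, and convergence propagates by Vitali's theorem. So $X$ continues along the balls as a limit field.

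\begin{lemma}\label{flow}\sl The local flow of a limit field $X$ on $U$ extends to a holomorphic map $\Phi$ from a neighborhood of $U\times\{\re T\ge0\}$ into $\overline D$. There are a compact set $K\subset D$ and $\theta>0$, independent of $X$, such that whenever $X(z)\ne0$ the set
$$
\{j:\ \Phi(z,T)\in f^j(K)\hbox{ for some }T\ge0\}
$$
has lower density at least $\theta$.
\end{lemma}

\pf We work locally, with $v$ as in (\ref{vk}). Locally uniformly in $(z,T)$,
\begin{equation}\label{depth}
\delta(g_i+\varepsilon_iTv)=\delta(g_i)+\varepsilon_i(\kappa\re T+o(1)).
\end{equation}
Hence a subsequence of $\Phi_i(z,T):=f^{k_i}(g_i(z)+\varepsilon_iTv(z))$ converges to a map $\Phi$ on a neighborhood of $\{\re T\ge0\}$. For small $T$ we have $g_i(\Phi_i(z,T))=g_i(z)+\varepsilon_iTv(z)$. It follows that $G(\Phi(z,T))=G(z)$ and
$$
\partial_T\Phi=W(\Phi)v(z)=\kappa(z)Z(\Phi).
$$
By Lemma \ref{exist}, $\kappa$ is constant along curves on which $G$ is constant. Thus $\partial_T\Phi=X(\Phi)$, and $\Phi$ extends the flow.

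For the second assertion we use Pliss' counting argument. Put $c:=c_0/2$, and consider the chain given by $g_i(z)$, of order $k=k_i$. The numbers $a_l:=-\log\delta(x_l)-cl$ satisfy $a_l\ge cl-C$ and $a_{l+1}-a_l\le\log L$. Let $b_j:=\min_{j\le l\le k}a_l$, and call $j$ {\it good} if $b_j=a_j$. Then $b_{j+1}-b_j$ is at most $\log L$, and vanishes unless $j$ is good. So for $N\le k$ at least $\theta N-C$ indices $j<N$ are good, where $\theta:=c/\log L$. Passing to a diagonal subsequence, we obtain a set of lower density at least $\theta$ whose elements are good for all large $i$.

Let $j$ be a large element of this set. Then $\delta(x_{j+l})\le\delta(x_j)e^{-cl}$ and $\delta(x_j)\le\delta_c$. Push the chain for time $t_i:=\log(\delta_c/\delta(x_j))$, which is bounded in $i$. By Lemma \ref{push}, $x_j(t_i)\in K:=\{\delta\ge\delta_c/2\}$, so $x_0(t_i)\in f^j(K)$.

Since $W(z)\ne0$, (\ref{cauchy}) shows that $\delta(g_i(z))/\varepsilon_i$ is bounded. We may assume that it tends to $r>0$ and that $t_i\to t$. Put $T:=(e^t-1)r/\kappa(z)$. We have
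$$
x_k(t_i)=g_i(z)+(e^{t_i}-1)\xi(g_i(z))+O(\varepsilon_i^2).
$$
This point differs from $g_i(z)+\varepsilon_iTv(z)$ by a vector $w_i=O(\varepsilon_i)$ with $\delta'(g_i(z))w_i=o(\varepsilon_i)$. By (\ref{cauchy}), $x_0(t_i)\to\Phi(z,T)$. Hence $\Phi(z,T)\in f^j(K)$.\qed

\begin{lemma}\label{finite}\sl Let $O$ be a neighborhood of a strongly pseudoconvex point $p\in\partial D$ such that $Q:=D\cap O$ is convex. The limit fields of uniformly escaping sequences on $Q$ span a real vector space of dimension at most $n^2+2n$.
\end{lemma}

\pf Let $X$ be such a field. The chains over $z\in Q$ satisfy both $\delta(x_j)\le Ce^{-c_0j}$ and $\delta(x_j)\le L^j\delta(z)$. A weighted geometric mean of these bounds gives $\sigma\le C\delta(z)^\gamma$ for some $\gamma>0$.

Push such a chain. While $x_0(t)\in Q$ we have $x_k(t)=g_i(x_0(t))$, so the bound for $\sigma$ persists. By (\ref{normal}), $\dot x_0=O(\delta(x_0)^\gamma)$, and both $\log\delta(x_0)$ and $\log\delta(x_k)$ have derivative $1+O(\delta(x_0)^\gamma)$. Fix a small $\delta_1>0$. For all $z$ sufficiently close to $p$, the curve $x_0(t)$ then reaches a fixed compact subset of $Q\cap\{\delta=\delta_1\}$, and on the way $\delta(x_k)/\delta(x_0)$ changes by a bounded factor. Therefore $\varepsilon_i/\delta(g_i(z))\le C/\delta(z)$.

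As $i\to\infty$, a subsequence of these curves converges to a Lipschitz curve on which $G$, and hence $\kappa$, is constant. So $\kappa$ is bounded near $p$. Now (\ref{WY}) and (\ref{normal}) give, near $p$,
$$
|X|\le C/\delta,\qquad |\im\delta'X|\le C\delta^\gamma .
$$

Thus $X$ has a distribution boundary value, again denoted by $X$, with CR components, and $\delta'X=\overline{\delta'X}$ on $\partial D$. It is smooth by a standard reflection argument (cf. \cite{FL}). Namely, apply a basis of tangential Cauchy--Riemann operators to the last equation. Since the Levi form is non-degenerate, the resulting $n$ equations can be solved for $X$. This gives $X=P\overline X$, where $P$ is a differential operator with smooth coefficients. The wave front set of $X$, a boundary value from $D$, lies in one half of the characteristic line bundle, and that of $\overline X$ lies in the other half. Both are therefore empty.

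So $iX$ defines a smooth infinitesimal CR automorphism of $\partial D$ near $p$, whose germ at $p$ determines $X$. At a strongly pseudoconvex point such germs form a space of dimension at most $n^2+2n$ \cite{CM}.\qed

For each $m\ge1$, a generic point of $V$ is the center of a coordinate polydisc $U$ in which $V=\{y=0\}$ and $f^m$ takes the form $(y,w)\mapsto(y^\ell,w)$, with $\ell\ge2$, for suitable coordinates in the target. Let $\tau(y,w):=(e^{2\pi i/\ell}y,w)$. We call $(U,\tau)$ a {\it ramification chart} for $f^m$.

\begin{proposition}\label{key}\sl Let $(U,\tau)$ be a ramification chart and $E\subset U$ a relatively closed $\tau$-invariant polar set. No $\tau$-invariant holomorphic vector field on $U\setminus E$ is a limit field near every point of $U\setminus E$.
\end{proposition}

\pf Suppose that $X$ is such a field. Its flow $\Phi_T=\Phi(\cdot,T)$ is bounded, so it extends holomorphically to $U\times\{\re T>0\}$, and so does $J\circ\Phi$. By Vitali's theorem $\Phi_T\to{\rm id}$ on $U$ as $T\downarrow0$. The identity $\Phi_T'X=\partial_T\Phi_T$, for a small $T>0$, shows that $X$ extends holomorphically to a neighborhood of the center $x$ of $U$.

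Being $\tau$-invariant, $X$ is tangent to $V$. Hence $J(\Phi_T(x))=0$ for small $T>0$, and by analyticity for all $T>0$. Since $J$ is Lipschitz, Cauchy's inequality yields
$$
|J(\Phi_T(z))|\le C|z-x|\qquad\hbox{for all $T\ge0$ and all $z$ near $x$.}
$$
Take $z\notin E$ with $X(z)\ne0$. By Lemma \ref{flow}, $\min_K|J\circ f^j|\le C|z-x|$ for a set of $j$ of lower density at least $\theta$. For $z$ close enough to $x$ this contradicts Proposition \ref{forward}.\qed

\section{Extremal Branches}\label{extremal}

The numbers $M_k:=\max_{\overline D}|J_k|$ are submultiplicative. Hence $M_k=e^{\beta k+o(k)}$ and $M_k\ge e^{\beta k}$ for some $\beta$. As $\int_D|J_k|^2=d^k\,{\rm vol}(D)$, we have $\beta\ge\frac12\log d$. Put
$$
M_k^*:=\max_{0\le j\le k}e^{\beta j}M_{k-j}.
$$
Then $M^*_{k+1}\le M_1M^*_k$. Moreover $M_k^*/M_k$ is bounded along a subsequence: take all $k$ if $M_ke^{-\beta k}$ is bounded, and the record times of this sequence otherwise.

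For $A\ge1$, a point $x\in D$ is {\it $A$-extremal} of order $k$ if $|J_k(x)|\ge M_k^*/A$. We use the same term for the chain with $x_k=x$, and for a branch all of whose values are $A$-extremal. An $A$-extremal chain has $|J_j(x_j)|\ge e^{\beta j}/A$. By (\ref{cauchy}) and the relation $J_j(x_j)=J(x_j)J_{j-1}(x_{j-1})$, it follows that
\begin{equation}\label{ext}
\delta(x_j)\le C_Ae^{-2c_0j},\qquad |J(x_j)|\ge\frac{e^{\beta j}}{AM_{j-1}}\ge c_Ae^{-c_0j/4}\quad(j\ge1).
\end{equation}
In particular, a sequence of $A$-extremal branches whose orders tend to infinity is uniformly escaping.

\begin{lemma}\label{extpush}\sl For each $A$ there are $C_A,\varepsilon_A>0$ such that every $A$-extremal chain satisfies $\delta(x_j)\le C_A\delta(x_0)e^{-c_0j}$. If $e^t\delta(x_0)\le\varepsilon_A$, then Lemma \ref{push} applies with $c=c_0$, and
\begin{equation}\label{jac}
1/2\le|J_k(x_k(t))/J_k(x_k)|\le2 .
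\end{equation}
\end{lemma}

\pf Let $\varepsilon:=\max_j\delta(x_j)e^{c_0j}$. By Lemma \ref{push} and (\ref{ext}), if $\varepsilon e^t\le\delta_{c_0}$ then
$$
\sum_{j=1}^k\left|\frac{J(x_j(t))}{J(x_j)}-1\right|\le C_A(\varepsilon e^t)^{1/2}.
$$
So there is $a=a(A)\in(0,\delta_{c_0}]$ such that (\ref{jac}) holds when $\varepsilon e^t\le a$. It remains to prove that $\varepsilon\le C_A\delta(x_0)$.

Consider first a $2A$-extremal chain with $\varepsilon\ge a/2$. By (\ref{ext}), both $\varepsilon$ and the index at which it is attained are bounded in terms of $A$. Since $\delta(x_0)\ge L^{-j}\delta(x_j)$, the inequality follows. An $A$-extremal chain with $\varepsilon<a/2$ is brought to this case by pushing it for time $\log(a/\varepsilon)$. This changes each ratio $\delta(x_j)/\delta(x_0)$ by a factor of at most $4$.\qed

\begin{lemma}\label{univ}\sl For each $A$ there is $r_A\in(0,1)$ with the following property. Let $x$ be $A$-extremal of order $k$, and let $\mathcal E\Subset D$ be a complex affine image of the unit ball, centered at $z=f^k(x)$. Then the concentric ellipsoid $r_A\mathcal E$ carries an $A^3$-extremal branch $g$ with $g(z)=x$.
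\end{lemma}

\pf Choose affine coordinates in the target so that $\mathcal E$ is the unit ball. Let $g=\sum P_m$ be the homogeneous expansion of the local inverse of $f^k$ with $g(z)=x$. We claim that $|P_m|\le Cr^{-m}$ on the unit sphere, with $r=r(A)>0$.

By continuity it suffices to prove this when $z$ is a regular value of $f^k$, and in a dense set of directions. By Sard's theorem, $f^k$ is then transversal to almost every complex line through $z$. In such a line take a disc $\Delta$ about $z$, of radius between $1/2$ and $1$, whose boundary contains no critical value of $f^k$. Let $S$ be the component of $f^{-k}(\Delta)$ through $x$. It is a smooth curve, and $\pi:=f^k|_S$ is a proper map onto $\Delta$. The function $h:=J_k/M_k$ has the same zeroes on $S$ as $d\pi$, with multiplicities.

We use Ahlfors' method. Let $\lambda_S$, $\lambda_\Delta$ be the Poincar\'e metrics. The function
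$$
w:=\log\bigl(|h|\,\lambda_S/\pi^*\lambda_\Delta\bigr)
$$
is continuous on $S$. It is subharmonic, because the two metrics have the same constant negative curvature and $\lambda_S\ge\pi^*\lambda_\Delta$. At each end of $S$ the map $\pi$ is a covering of annuli, so $\lambda_S/\pi^*\lambda_\Delta\to1$ there. Hence $w\le0$, and the hyperbolic derivative of $\pi$ at $x$ is at least $|h(x)|\ge1/A$. Apply Landau's theorem to the composition of $\pi$ with the universal covering of $S$. It shows that $g$ extends to a disc of radius $r(A)$ in $\Delta$, with values in $D$. The claim now follows from Cauchy's inequalities.

Thus $g$ is holomorphic on $r\mathcal E$. It is a branch there, since $f^k(\partial D)\subset\partial D$. Harnack's inequality for the non-negative pluriharmonic function $\log(M_k^*/|J_k\circ g|)$ shows that $r_A:=r/2$ has the required property.\qed

Fix a non-empty open set $\Sigma_0\subset\partial D$ whose closure consists of points of strong convexity.

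\begin{lemma}\label{box}\sl Given $A$, let $z\in D$ be sufficiently close to $\partial D$, with nearest boundary point $p\in\Sigma_0$. There is a neighborhood $O$ of $p$ such that $Q:=D\cap O$ is convex, contains $z$, and has the following property. Every $A$-extremal point $x\in f^{-k}(z)$, of any order $k$, is the value at $z$ of a $2A^3$-extremal branch on $Q$.
\end{lemma}

\pf Take unitary coordinates $(y,w)\in\CC^{n-1}\times\CC$ centered at $p$, with $z=(0,\varrho)$ and $\delta=\lambda\re w+O(|y|^2+|w|^2)$, $\lambda>0$. Put $\hat y:=y/\sqrt\varrho$ and $\hat w:=w/\varrho$. On bounded sets in these variables,
$$
\delta/(\lambda\varrho)=\re\hat w+O(|\hat y|^2+\varrho).
$$
By Lemma \ref{univ} there is an $A^3$-extremal branch $g$ with $g(z)=x$ on a ball $B$ about $(0,1)$ in the variables $(\hat y,\hat w)$, of radius depending only on $A$. Let
$$
O:=\{|\hat y|<s,\ |\im\hat w|<s,\ |\re\hat w|<1+s\},
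$$
where $s$ is small compared with this radius. For small $\varrho$ the set $Q$ is convex, and $Q\cap\{\delta\ge\delta(z)\}\subset B$.

Consider a $4A^3$-extremal chain with $x_0\in Q$ and $\delta(x_0)<\delta(z)$. We push it until $\delta(x_0(t))=\delta(z)$, and claim that $x_0(t)$ ends in $B$. Write $\delta=\delta(x_0(t))$. By Lemmas \ref{extpush} and \ref{push}, during the push $\delta(x_j(t))\le C_A\delta e^{-c_0j}$. Hence (\ref{normal}) gives
$$
\delta'(x_0(t))Y_0=\delta\,(1+O(\sqrt\delta)),
$$
and $\log\delta$ increases at a rate close to $1$. Apply (\ref{tele}) with $l$ equal to the smaller of $k$ and $\lfloor|\log\delta|/(4\log L)\rfloor$. We get $|Y_0|\le C_A\delta^{1/2+\gamma}$ for some $\gamma\in(0,1/4]$, so the total displacement is $O(\varrho^{1/2+\gamma})$. Along the way $\delta'=\lambda\,dw+O(\sqrt\varrho)$, so $\im w$ changes by $O(\varrho^{1+\gamma})$. Thus $\hat y$ and $\im\hat w$ change by $O(\varrho^\gamma)$, and the claim follows.

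Now continue $g$ along a segment in $Q$ starting at $z$. As long as its value $x'$ stays $4A^3$-extremal, let $x^*$ be the result of pushing $x'$ as above, with $x^*=x'$ if $\delta(f^k(x'))\ge\delta(z)$. The point $x^*$ moves continuously in $f^{-k}(B)$ and starts at $x$. It therefore lies in $g(B)$ and is $A^3$-extremal. By (\ref{jac}), $x'$ is in fact $2A^3$-extremal. This improved bound and Lemma \ref{univ} allow us to continue to the end of the segment. Since $Q$ is convex, we obtain the required branch.\qed

A germ of a vector field at $z\in D$ is called {\it extremal} if, for some $A$, it is a limit field of a sequence of $A$-extremal branches near $z$. Such germs exist at some point. Indeed, for a suitable $A$ there are $A$-extremal points of arbitrarily high order. By Lemma \ref{extpush} we can push them to $2A$-extremal points lying over a fixed compact set, and then Lemmas \ref{univ} and \ref{exist} apply. Since $M^*_{k+1}\le M_1M_k^*$, the map $f_*$ takes extremal germs at $z\notin V$ to extremal germs at $f(z)$.

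\begin{lemma}\label{brown}\sl Let $X_1,\dots,X_q$ be extremal germs at $z$. For almost every Brownian path from $z$, stopped on leaving $D$, there are $A'$ and subsequences of the defining branches that continue along the whole path with $A'$-extremal values. In particular, the $X_l$ continue along the path as extremal germs.
\end{lemma}

\pf Almost surely the path $z_t$ avoids the critical values of all iterates of $f$ for $t>0$. So each defining branch $g$, of order $k$, continues along it. The process $\log(M_k^*/|J_k(g(z_t))|)$ is a non-negative local martingale with initial value at most $\log A$. The probability that it ever exceeds $\log A'$ is at most $\log A/\log A'$.

Hence, for each $i$, the $i$th branches of all $q$ sequences stay $A'$-extremal with probability at least $1-q\log A/\log A'$. With at least the same probability this happens for infinitely many $i$. Letting $A'\to\infty$ proves the first assertion. The second follows from Lemma \ref{univ} and the remark preceding Lemma \ref{flow}.\qed

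\begin{proposition}\label{polar}\sl The closure $E_1$ of $\bigcup_{m\ge1}f^m(V)$ in $D$ is polar. It is disjoint from some set $Q$ as in Lemma \ref{finite}.
\end{proposition}

\pf Let $X_1,\dots,X_q$ be extremal germs at one point, linearly independent over $\RR$. A Brownian path leaves $D$ through $\Sigma_0$ with positive probability. By Lemmas \ref{brown} and \ref{box}, the $X_l$ continue to independent limit fields of extremal branches on a common set $Q$. By Lemma \ref{finite}, $q\le n^2+2n$.

Take $q$ as large as possible, and let $D_0$ be the set of points that carry $q$ independent extremal germs. It is open and contains $Q$. Near each of its points there are $q$ holomorphic fields whose real span contains all extremal germs at all nearby points. By Lemma \ref{brown}, $D\setminus D_0$ is polar. It remains to show that $f^m(V)\cap D_0=\emptyset$ for $m\ge1$.

Suppose not. Then there is a ramification chart $(U,\tau)$ for $f^m$ such that $q$ fields as above are defined on $f^m(U)$. Let $X$ be an extremal germ at a point of $(U\cap D_0)\setminus V$. The germ $f^m_*X$ is extremal, so it is a linear combination of these fields and extends holomorphically to $f^m(U)$. Pulling back, we extend $X$ to a $\tau$-invariant holomorphic field on $U\setminus V$. By Lemma \ref{brown}, the open set on which its germ is extremal has polar complement in $U$. We enlarge this complement to a $\tau$-invariant closed polar set and obtain a contradiction with Proposition \ref{key}.\qed

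\section{Typical Branches}\label{typical}

Put $D_1:=D\setminus E_1$. Then $f^{-j}(D_1)\subset D_1$, and $f^j:f^{-j}(D_1)\to D_1$ is a covering of degree $d^j$. All these sets have polar complements in $D$. Hence they are connected, and every loop in $D_1$ based in $f^{-j}(D_1)$ is homotopic to a loop in $f^{-j}(D_1)$.

For $z\in D_1$ let $\mathcal T_z$ be the set of backward orbits $\omega=(x_j)_{j\ge0}$ with $x_0=z$. We give it the probability measure under which each $x_j$ is uniformly distributed on $f^{-j}(z)$. Lifting a path in $D_1$ from $z$ to $z'$ gives a measure-preserving bijection $\mathcal T_z\to\mathcal T_{z'}$.

On a simply connected domain $U\subset D_1$ containing $z$, each $\omega$ defines branches $g_j$ of order $j$ with $g_j(z)=x_j$. We estimate them by a volume count, as is usual in holomorphic dynamics (see, e.g., \cite{BD}). The $d^j$ branches of order $j$ have disjoint images. By the Borel--Cantelli lemma, almost surely ${\rm vol}\,g_j(U)\le C_\omega d^{-j/2}$. Suppose that $D\cap B(z',s)\subset U$, with $z'\in U$ and $s\le 1$. By (\ref{cauchy}), $g_j(U)$ contains the ball of radius $cs\,\delta(g_j(z'))$ about $g_j(z')$. Therefore
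\begin{equation}\label{typ}
\delta(g_j(z'))\le C_\omega s^{-1}e^{-c_0j}.
\end{equation}

So $(g_j)$ is almost surely escaping. By (\ref{tele}), the limit
$$
Y_\omega:=\lim_{j\to\infty}(f^j)'(g_j)\,\xi(g_j)
$$
exists locally uniformly on $U$, and $|Y_\omega|\le C$ by (\ref{cauchy}). By (\ref{WY}), the limit field of any subsequence of $(g_j)$ is pointwise a non-negative multiple of $Y_\omega$. Two such fields have a real holomorphic ratio, so they differ by a positive constant. Thus almost every $\omega$ determines a limit field $X_\omega$ up to a positive factor. This assignment is measurable, and it commutes with continuation along paths in $D_1$ and with $f_*$.

\begin{proposition}\label{one}\sl For each $z\in D_1$, almost all the germs $X_\omega$ are positive multiples of a single germ.
\end{proposition}

\pf Let $Q\subset D_1$ be given by Proposition \ref{polar}, and let $Q'$ be its intersection with a small ball about the point $p$ of Lemma \ref{finite}. By (\ref{typ}), almost every sequence $(g_j)$ is uniformly escaping on $Q'$. By Lemma \ref{finite} and continuation along paths, for every $z\in D_1$ there is a smallest finite-dimensional real space $\mathfrak h_z$ of germs at $z$ that contains $X_\omega$ almost surely.

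Let $\mu_z$ be the distribution of the line $\RR X_\omega$ in the projective space $\mathbb P(\mathfrak h_z)$. Continuation along a path from $z$ to $z'$ takes $(\mathfrak h_z,\mu_z)$ to $(\mathfrak h_{z'},\mu_{z'})$. Let $\Gamma_z\subset GL(\mathfrak h_z)$ be the monodromy group along loops in $D_1$, and $H_z$ its real Zariski closure. The stabilizer in $PGL_N(\RR)$ of a probability measure on $\mathbb P^{N-1}(\RR)$ is the group of real points of an algebraic group (\cite[Theorem 3.2.4]{Z}, based on a lemma of Furstenberg; see also \cite{Da}). Hence $H_z$ preserves $\mu_z$.

Let $x\in f^{-j}(z)$. The conditional distribution of $\RR X_\omega$ given $x_j=x$ is $f^j_*\mu_x$. In particular $f^j_*$ maps $\mathfrak h_x$ into $\mathfrak h_z$, and it is an isomorphism because the dimensions agree. Loops at $x$ can be taken in $f^{-j}(D_1)$, so $f^j_*$ conjugates $\Gamma_x$ into $\Gamma_z$, and therefore $H_x$ into $H_z$. These two real algebraic groups are isomorphic, by continuation from $x$ to $z$. They have the same dimension and the same finite number of components, so $f^j_*$ conjugates $H_x$ {\it onto} $H_z$. It follows that $\Gamma_z$ preserves $f^j_*\mu_x$.

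If $x'$ is another point of $f^{-j}(z)$, a path from $x$ to $x'$ in $f^{-j}(D_1)$ projects to a loop whose monodromy takes $f^j_*\mu_x$ to $f^j_*\mu_{x'}$. These measures are therefore equal. In other words, the line $\RR X_\omega$ is independent of $(x_1,\dots,x_j)$ for every $j$. Being a measurable function of $\omega$, it is almost surely constant.

Finally, $X$ and $-X$ cannot both be limit fields. Otherwise, by Lemma \ref{flow}, the orbits of $X$ would be bounded entire curves.\qed

We obtain a multivalued holomorphic field $X$ on $D_1$. Its determinations at a point are limit fields and differ by positive constants, and $f_*X$ is a positive multiple of $X$. Let $D_2:=D_1\setminus\{X=0\}$. The set $D\setminus D_2$ is relatively closed and polar.

\begin{lemma}\label{single}\sl For every ball $B\Subset D$, the field $X$ has a single-valued determination on $B\cap D_2$.
\end{lemma}

\pf Fix a local determination of $X$ in $D_2$, and put $r_\omega:=|Y_\omega|/|X|$. For almost every $\omega$ we can write $X=\kappa Z$ for a convergent subsequence of $(g_j)$. By (\ref{WY}) and (\ref{depth}),
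$$
\varepsilon_j^{-1}\delta(g_j+\varepsilon_jTv)\to\kappa\,(r_\omega+\re T)
$$
locally uniformly along this subsequence. Hence $-\log(\kappa(r_\omega+\re T))$ is plurisubharmonic on $\{(z,T):\re T>-r_\omega(z)\}$. This domain is therefore pseudoconvex, which means that $-r_\omega$ is plurisubharmonic.

Let $r$ be the mean of $r_\omega$ over $\omega$. It is positive, continuous and superharmonic. The function $r|X|$ is the mean of $|Y_\omega|$, so it is single-valued. Thus $\alpha:=d\log r$ is a single-valued closed $1$-form on $D_2$, and it suffices to show that its periods in $B\cap D_2$ vanish.

From $\Delta\log r\le-|\alpha|^2$ we get
$$
\int\chi^2|\alpha|^2\le4\int|d\chi|^2,\qquad\chi\in C_0^\infty(D_2).
$$
Since $D\setminus D_2$ is polar, every test function on $D$ is a $W^{1,2}$-limit of test functions on $D_2$ supported in a fixed compact subset of $D$. Hence $\alpha\in L^2_{\rm loc}(D)$. The same approximation, applied to test forms, shows that $d\alpha=0$ in $D$. So $\alpha$ is exact on $B$.\qed

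We can now finish the proof. Since $V\ne\emptyset$, there is a ramification chart $(U,\tau)$ for $f$ such that $f(U)$ lies in a ball $B\Subset D$. Let $X'$ be a single-valued determination of $X$ on $B\cap D_2$. Its pullback under $f$ is a $\tau$-invariant holomorphic field on $U\cap f^{-1}(D_2)$, the complement of a relatively closed $\tau$-invariant polar set. Near every point this pullback is a positive multiple of a determination of $X$, hence a limit field. This contradicts Proposition \ref{key}.

Therefore $d=1$, and Theorem \ref{main} is proved.\qed

\end{document}
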